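\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\n}{\mathbf n}
\newcommand{\q}{\mathbf q}
\newcommand{\id}{\mathbf 1}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The planar XY transition is of infinite order]{The phase transition in the planar XY model\\ is of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

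\begin{document}

\begin{abstract}
We prove that the free energy and all spin correlations of the XY model on the square lattice are infinitely differentiable in the temperature, including at the Berezinskii--Kosterlitz--Thouless point. This confirms a prediction of Kosterlitz and Thouless. It follows from a tree-decay bound on truncated energy correlations that is uniform across the transition. The proof rests on a regeneration property of currents in annuli, on inequalities of Ginibre type, and on the recently determined value of the critical stiffness~\cite{OA1}.
\end{abstract}

\maketitle

\section{Introduction and main result}

The \emph{XY model} at inverse temperature $\beta>0$ on a finite graph $G=(V,E)$ places a spin $\sigma_v=e^{i\theta_v}$ at each vertex, with joint law
\[
\frac1{Z_{G,\beta}}\exp\Big(\beta\sum_{e\in E}\mathcal E_e\Big)\prod_{v\in V}\frac{d\theta_v}{2\pi},
\qquad \mathcal E_{vv'}=\cos(\theta_v-\theta_{v'}).
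\]
Expectations are denoted by $\langle\cdot\rangle_{G,\beta}$. We study the \emph{free energy} and the \emph{spin correlations}
\[
f(\beta)=\lim_{N\to\infty}N^{-2}\log Z_{\TT_N,\beta},
\qquad
\langle\sigma^{\q}\rangle_{\ZZ^2,\beta}=\lim_{G\nearrow\ZZ^2}\Big\langle\prod_v\sigma_v^{\q_v}\Big\rangle_{G,\beta},
\]
where $\TT_N=(\ZZ/N\ZZ)^2$ and $\q:\ZZ^2\to\ZZ$ has finite support.

Berezinskii~\cite{Ber} and Kosterlitz and Thouless~\cite{KT} predicted that the unbinding of vortices causes a phase transition in this model, now called the BKT transition. Fr\"ohlich and Spencer~\cite{FS} proved that it occurs. Van Engelenburg and Lis~\cite{vEL}, and independently Aizenman, Harel, Peled and Shapiro~\cite{AHPS}, found proofs through the dual height function. By~\cite{vEL} there is $\beta_c\in(0,\infty)$ such that the two-point function decays exponentially for $\beta<\beta_c$, and no faster than the inverse distance for $\beta\ge\beta_c$. Recent preprints of OpenAI obtain the critical exponent $1/4$~\cite{OA1} and the essential singularity of the correlation length~\cite{OA3}.

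These results concern the decay of spin correlations. The main thermodynamic prediction of the theory~\cite{KT,Kos} is that the transition has \emph{infinite order}: although the correlation length diverges, every derivative of $f$ is continuous at $\beta_c$. Such behaviour is known from an exact solution for the F model~\cite{Lieb}. Renormalisation group methods control related models in perturbative regimes~\cite{Falco,BPR,PW}. For the XY model, $f$ is $C^1$ because the translation invariant Gibbs measure is unique~\cite{BFL,MMP}. D'Alimonte and Lammers~\cite{DL} proved that $f$ is analytic on $(0,\beta_c)$, and they discuss the order of the transition as an open problem. To our knowledge it was not known even that the specific heat is finite at $\beta_c$.

\begin{theorem}[The transition is of infinite order]\label{T:main}
The free energy $f$ is infinitely differentiable on $(0,\infty)$. So is $\beta\mapsto\langle\sigma^{\q}\rangle_{\ZZ^2,\beta}$ for every $\q$.
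\end{theorem}

Derivatives of $f$ are sums of truncated correlations (joint cumulants) of the local energies, and we bound these at all orders. For points $x_1,\dots,x_n$, let $d_1,\dots,d_{n-1}$ be the edge lengths of a minimal spanning tree in the supremum distance, with lengths below $1$ replaced by $1$. Let $d=\max_id_i$.

\begin{theorem}[Uniform tree decay]\label{T:tree}
Let $n\ge2$, $\eps>0$, and let $\cJ\subset(0,\infty)$ be compact. There is $C<\infty$ such that for all $\beta\in\cJ$ and all distinct edges $e_1,\dots,e_n$ with midpoints $x_1,\dots,x_n$,
\[
\big|\langle\mathcal E_{e_1};\dots;\mathcal E_{e_n}\rangle_{\ZZ^2,\beta}\big|\le C\,d^{-2+\eps}\prod_{i=1}^{n-1}d_i^{-2}.
\]
\end{theorem}

For $n=2$ this says that energy covariances decay at least like $|x_1-x_2|^{-4+\eps}$. Up to $\eps$, the exponents are those of a field of scaling dimension two, as the spin-wave picture predicts for $\beta\ge\beta_c$. It is also expected that $f$ is analytic on $(\beta_c,\infty)$ and not analytic at $\beta_c$. We prove neither of these two statements.

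Our main tool is a regeneration property of the current representation. Each annulus carries an event on which the current inside, viewed up to reversal, forgets the current outside. The probability that many annuli all fail to regenerate is bounded by a product, and each factor is an explicit ratio of four partition functions. We show that for annuli of aspect ratio $K$ this factor is at most $K^{-2+\eps}$ at all but a small fraction of scales, uniformly in $\beta$. No renormalisation group map is constructed.

We use one recent result without proof, namely the value of the stiffness at $\beta_c$ from the preprint~\cite{OA1} (Theorem~\ref{T:critical} below). Without it, the argument gives smoothness at every $\beta$ but one (Remark~\ref{R:input}). The preprints~\cite{OA1,OA2} are also the closest earlier work in method. At a fixed temperature they prove a free field limit by cutting and folding, a gap for the stiffness, and limits for the interaction of pinned sets. Sections~\ref{S:GFF}--\ref{S:fast} contain counterparts of these three statements. We need them at finite scales and uniformly as $\beta\nearrow\beta_c$, so we give full proofs.

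The plan is the following.
\begin{itemize}
\item Section~\ref{S:height} sets up the height function, the correlation inequalities and the stiffness.
\item Section~\ref{S:regen} constructs the regeneration events and proves the product bound.
\item Section~\ref{S:GFF} shows that the height function is close to a free field at scales where the stiffness is nearly constant.
\item Section~\ref{S:gap} shows that few scales have stiffness strictly between $0$ and $2/\pi$.
\item Section~\ref{S:fast} estimates the probability of regeneration at scales close to a free field.
\item Section~\ref{S:end} deduces the two theorems.
\end{itemize}
Throughout, $\cJ\subset(0,\infty)$ is a fixed compact interval containing $\beta_c$, and $\beta\in\cJ$. Constants $c,C$ may depend on $\cJ$ but not on $\beta$.

\section{The height function and its stiffness}\label{S:height}

\subsection{Currents}
We recall the current expansion, as in~\cite{vEL}. A current $\n$ assigns a nonnegative integer to each directed edge, and $\delta\n$ is its divergence. The partition function is the sum over $\delta\n=0$ of the weights $\prod_{\vec e}(\beta/2)^{\n_{\vec e}}/\n_{\vec e}!$. Let $\PP$ be the corresponding probability measure on the torus. Shifting the summation variable shows that for any current $\mathbf m$,
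\begin{equation}\label{E:moments}
\E\Big[\prod_{\vec e}\n_{\vec e}(\n_{\vec e}-1)\cdots(\n_{\vec e}-\mathbf m_{\vec e}+1)\Big]=(\beta/2)^{\sum_{\vec e}\mathbf m_{\vec e}}\,\langle\sigma^{\delta\mathbf m}\rangle_{\TT_N,\beta}.
\end{equation}
In particular all moments of $\n_{\vec e}$ are bounded uniformly in $N$. We write $|\n|_e$ for the sum of $\n$ over the two directions of $e$.

The net current, read on dual edges, is an integer-valued $1$-form $k$ with zero circulation around each plaquette. Its weight is $\prod_eI_{k_e}(\beta)$, where $I_j=I_{-j}$ is the modified Bessel function. Given $k$, the currents on different edges are independent, and the law on $e$ depends only on $k_e$. A function of the current is \emph{even} if it is invariant under reversal of all directions, which sends $k$ to $-k$. From now on all graphs are drawn on the dual lattice, which we also call $\ZZ^2$ or $\TT_N$.

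\subsection{Inequalities of Ginibre type}
Let $E$ be a finite set and $w(k)=\prod_{e\in E}w_e(k_e)$ for $k\in\ZZ^E$. Each $w_e(j)$ is either $I_j(\beta_e)$ or $e^{-\lambda_ej^2}$, with $\beta_e,\lambda_e>0$. For $\Lambda\subset\ZZ^E$, let $w(\Lambda)$ be its total weight and $\PP_\Lambda$ the normalised restriction of $w$. A function is \emph{positive definite} if it is a mixture of the functions $\cos\ip tk$, $t\in\RR^E$, with respect to a finite positive measure. Indicators of subgroups are positive definite, and the class is closed under products.

The next lemma comes from the duplication method of Ginibre~\cite{Gin}; see also~\cite{MMP,AHPS,vEL2}. For Gaussian weights, parts (iii) and (iv) are due to Regev and Stephens-Davidowitz~\cite{RS}.

\begin{lemma}\label{L:Gin}
Let $\Lambda'\subset\Lambda$ be subgroups of $\ZZ^E$, let $z\in\ZZ^E$, $t\in\RR^E$, and let $X,Y$ be positive definite.
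\begin{enumerate}[(i)]
\item $\E_{z+\Lambda}X\le\E_\Lambda X$ and $\E_\Lambda[XY]\ge\E_\Lambda X\,\E_\Lambda Y$.
\item $\E_{\Lambda'}X\ge\E_\Lambda X$ and $\E_{\Lambda'}e^{\ip tk}\le\E_\Lambda e^{\ip tk}$.
\item Each of the functions $\psi(z)=w(z+\Lambda)/w(\Lambda)$, $\psi(t)=\E_\Lambda\cos\ip tk$ and $\psi(t)=\E_\Lambda e^{\ip tk}$ is nonnegative and satisfies $\psi(a+b)\psi(a-b)\ge\psi(a)^2\psi(b)^2$. In particular
\[
\psi(a+b)+\psi(a-b)\ge2\psi(a)\psi(b).
\]
\item $w(z+\Lambda')/w(\Lambda')\le w(z+\Lambda)/w(\Lambda)$.
\item If $v=\E_\Lambda\ip tk^2$, then $\E_\Lambda\cos\ip tk\ge e^{-v/2}$ and $\E_\Lambda e^{\ip tk}\ge e^{v/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each factor of $w$, and hence $w$ itself, satisfies $w(a)w(b)=\sum_cg_c(a+b)g_c(a-b)$ with even functions $g_c\ge0$. For a Gaussian factor this is the parallelogram law. For a Bessel factor, compare coefficients in
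\[
\sum_{a,b}I_a(\beta)I_b(\beta)x^{a+b}y^{a-b}=\sum_{c\ge0}\frac{(\beta/2)^c}{c!}(x+x^{-1})^c(y+y^{-1})^c .
\]
Therefore
\begin{equation}\label{E:gram}
\sum_{a\in z+\Lambda,\;b\in z'+\Lambda}w(a)w(b)U(a+b)V(a-b)=\sum_{c,\gamma}\Big(\sum_{u\in\gamma}g_c(u)U(u)\Big)\Big(\sum_{u\in\gamma-2z'}g_c(u)V(u)\Big),
\end{equation}
where $\gamma$ runs over the cosets of $2\Lambda$ in $z+z'+\Lambda$. This is nonnegative if $z'=0$ and $U=V$ is real. Now
\[
\cos\ip tb-\cos\ip ta=2\sin\tfrac12\ip t{a+b}\,\sin\tfrac12\ip t{a-b},
\]
and $\cosh\ip ta-\cosh\ip tb$ factorises in the same way. Inserting one such difference gives the first part of (i). Inserting two shows that cosines are positively correlated with each other and negatively correlated with $\cosh\ip tk$. This gives the rest of (i), and also (ii), since $\id_{\Lambda'}$ is positive definite.

Part (iii) is the Cauchy--Schwarz inequality in~\eqref{E:gram}. For the first function take $U=V=1$. For the other two take $z=z'=0$, $U=e^{\ip{s+t}{\cdot}/2}$ and $V=e^{\ip{s-t}{\cdot}/2}$, with $s,t$ both imaginary or both real. The inner sums are then real because $\gamma=-\gamma$, and taking $t=0$ shows that $\psi\ge0$.

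By (iii), $w(z+c+\Lambda')+w(z-c+\Lambda')\ge2w(z+\Lambda')w(c+\Lambda')/w(\Lambda')$. Summing over $c\in\Lambda/\Lambda'$ gives (iv). Finally, (iii) gives $\psi(t)\ge\psi(2^{-j}t)^{4^j}$, and $j\to\infty$ gives (v).
\end{proof}

For a finite subgraph $G$ of $\ZZ^2$, the \emph{free height function} $\PP_G$ is the measure $\PP_\Lambda$ with $w_e=I_\cdot(\beta)$ and $\Lambda=\{\nabla h:h\in\ZZ^{V(G)}\}$. Heights are defined up to an integer constant on each component. We use Lemma~\ref{L:Gin}(ii) in two ways.

\emph{Cutting.} Partition the edges of $G$ into subgraphs $G_i$. Then $\PP_G$ is $\bigotimes_i\PP_{G_i}$ conditioned on a subgroup. Passing to the product therefore increases Laplace transforms and variances of linear functions, and decreases expectations of positive definite functions. Cutting into single edges gives
\begin{equation}\label{E:bare}
\E_Ge^{\ip tk}\le\exp\Big(\beta\sum_e(\cosh t_e-1)\Big),\qquad\text{and hence}\qquad\|\ip tk\|_{L^p}\le C_p|t|,
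\end{equation}
where $|t|$ is the $\ell^2$ norm. These bounds persist under further subgroup constraints and Gaussian factors.

\emph{Lowering $\beta$.} We have the convolution identity $I_\cdot(\beta)=I_\cdot(\beta')*I_\cdot(\beta-\beta')$. So replacing $\beta$ by $\beta'<\beta$ on an edge amounts to writing $k_e=k'_e+k''_e$ and conditioning on the subgroup $\{k_e''=0\}$.

\subsection{The stiffness}
Let $B_L$ be the graph induced by $\{0,\dots,L-1\}^2$, and define
\[
\rho(\beta,L)=L^{-2}\,\E_{B_L}\Big[\Big(\sum_{e\text{ horizontal}}k_e\Big)^2\Big].
\]
This quantity is at most $\beta$ and is nondecreasing in $\beta$. Cut $B_L$ into copies of $B_\ell$ and treat the remaining edges by~\eqref{E:bare}. This gives
\begin{equation}\label{E:subadd}
\rho(\beta,L)^{1/2}\le\rho(\beta,\ell)^{1/2}+C(1/\ell+\ell/L)^{1/2},
\end{equation}
where the term $\ell/L$ is absent if $\ell$ divides $L$. Hence $\rho(\beta)=\lim_L\rho(\beta,L)$ exists. Moreover, the total variation of $j\mapsto\rho(\beta,2^j)$ is bounded uniformly on $\cJ$.

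\begin{theorem}[OpenAI~\cite{OA1}]\label{T:critical}
$\rho(\beta_c)=2/\pi$.
\end{theorem}

In~\cite{OA1} heights lie in $2\pi\ZZ$. The free coefficient defined in Section~2 of that paper is $a=4\pi^2\rho$, and the result is stated there as $a(b_c)=8\pi$.

\section{Regeneration across annuli}\label{S:regen}

For integers $r\ge1$ and $R\ge2r$, let $A=A(r,R)$ be the graph induced by $\{r\le|z|_\infty\le R\}$. Write $x$ and $y$ for the restrictions of $k$ to its inner and outer boundary circuits. A circuit is \emph{flat} if $k$ vanishes on it. The central quantity of this article is
\[
\alpha(A)=\frac{\PP_A(x=0,\,y=0)}{\PP_A(x=0)\,\PP_A(y=0)}\ge1 .
\]
We begin with a bound that holds at every scale.

\begin{lemma}\label{L:apriori}
For $A=A(r,R)$ and $1\le\ell\le r$,
\[
\log\alpha(A)\le C\min\Big\{\frac1{\log(R/r)},\ \rho(\beta,\ell)+\frac1\ell+\frac\ell r\Big\}.
\]
\end{lemma}

\begin{proof}
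Let $\Lambda$ be the group of $1$-forms on $A$ with zero circulation around each plaquette, and let $W$ be the circulation around the hole. Thus $\PP_A=\PP_\Lambda(\cdot\mid W=0)$. Let $\langle\cdot\rangle$ be the XY model on the plaquettes of $A$, with partition function $Z$. For a boundary edge $e$, let $\theta_e$ be the angle at the adjacent plaquette, and put
\[
U=\prod_{e\text{ inner}}e^{\beta\cos\theta_e},\qquad U'_\varphi=\prod_{e\text{ outer}}e^{\beta\cos(\theta_e-\varphi)}.
\]
Fourier expansion gives $\sum_{k\in\Lambda}w(k)e^{i\varphi W}=Z\langle UU'_\varphi\rangle$. Imposing $x=0$ replaces $U$ by a power of $I_0(\beta)$, and imposing $y=0$ does the same to $U'_\varphi$. Hence
\[
\alpha(A)=\frac1{\langle U\rangle\langle U'_{\pi/2}\rangle}\int_0^{2\pi}\langle UU'_\varphi\rangle\frac{d\varphi}{2\pi}.
\]
In a ferromagnetic XY model with nonnegative fields along both axes, $\cos\theta_u$ and $\sin\theta_v$ have nonpositive covariance~\cite{Mon,Dun}; see also~\cite{BLU}. Integrating over the strengths of the two fields gives $\langle UU'_{\pi/2}\rangle\le\langle U\rangle\langle U'_{\pi/2}\rangle$. Together with Lemma~\ref{L:Gin}(v), this yields
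\[
\alpha(A)\le\frac{\PP_\Lambda(W=0)}{\E_\Lambda\cos(\pi W/2)}\le\exp\big(\tfrac{\pi^2}8\,\E_\Lambda W^2\big).
\]
Now $W$ is the circulation along any of the circuits $|z|_\infty=s$. Averaging over $s$ with weights proportional to $1/s$ and using~\eqref{E:bare} gives the first bound. For the second, average uniformly over $r\le s\le2r$ and cut each of the four resulting trapezoids into copies of $B_\ell$.
\end{proof}

Write $\PP_A(x,y)$ for the joint law of the boundary data, and define
\[
s_A(x,y)=\frac{2\,\PP_A(x,0)\,\PP_A(0,y)}{\PP_A(0,0)\,\big(\PP_A(x,y)+\PP_A(-x,y)\big)}.
\]
This function is even in each argument. It takes values in $[0,1]$, by Lemma~\ref{L:Gin}(iii) for the subgroup $\{x=y=0\}$. We regard it as the conditional probability that $A$ regenerates.

For the rest of this section, $\PP$ is either the torus measure or a free height function on a subgraph of $\ZZ^2$. We assume that the full square enclosed by the outer circuit of each annulus is embedded in the underlying graph. Let $\xi$ be the configuration on and inside the inner circuit of $A$, and $\xi'$ the configuration on and outside the outer circuit. All constraints on $k$ are attached to faces. So the law of $(\xi,\xi')$ has the form $a(\xi)\PP_A(x,y)b(\xi')$, with $a$ even. If $U$ is even, averaging over the reversal of $\xi$ gives the \emph{regeneration identity}
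\begin{equation}\label{E:regen}
\E\big[U(\xi)\,s_A\,V(\xi')\big]=\frac1{\PP_A(0,0)}\Big(\sum_\xi a(\xi)\PP_A(x,0)U(\xi)\Big)\Big(\sum_{\xi'}b(\xi')\PP_A(0,y)V(\xi')\Big).
\end{equation}

\begin{definition}
A \emph{collared annulus} $\hat A$ is a translate of $A(r,R)$ with $R\ge8r$ even. It is the union of its \emph{core} $A$ and its \emph{collars} $A^-,A^+$, which are the corresponding translates of $A(2r,R/2)$, $A(r,2r)$ and $A(R/2,R)$.
\end{definition}

\begin{lemma}[Product bound]\label{L:product}
There is $C_0<\infty$ such that for any disjoint, possibly nested, collared annuli $\hat A_1,\dots,\hat A_m$,
\[
\E\prod_{j=1}^m(1-s_{A_j})\le\prod_{j=1}^mC_0\big(\alpha(A_j)-1\big).
\]
\end{lemma}

\begin{proof}
Let $u_j=(x_j,y_j)$ be the boundary data of the core $A_j$. We first show that their joint law satisfies
\begin{equation}\label{E:domination}
\PP(u_1,\dots,u_m)\le\prod_jC_0\,\PP_{\hat A_j}(u_j).
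\end{equation}
Apply Lemma~\ref{L:Gin}(iv) to the group of configurations with all $u_j=0$, and to the larger group obtained by dropping all constraints outside the $\hat A_j$. This gives
\[
\frac{\PP(u_1,\dots,u_m)}{\PP(0,\dots,0)}\le\prod_j\frac{\PP_{\hat A_j}(u_j)}{\PP_{\hat A_j}(0)}.
\]
Let $\partial_j$ be the event that both boundary circuits of $\hat A_j$ are flat. Conditioning on all the $\partial_j$ makes the annuli independent, and by Lemma~\ref{L:Gin}(ii) it increases $\PP(0,\dots,0)$. Thus $\PP(0,\dots,0)\le\prod_j\PP_{\hat A_j}(u_j=0\mid\partial_j)$. By Bayes' formula,
\[
\frac{\PP_{\hat A_j}(u_j=0\mid\partial_j)}{\PP_{\hat A_j}(u_j=0)}=\frac{\PP_{\hat A_j}(\partial_j\mid u_j=0)}{\PP_{\hat A_j}(\partial_j)}
\le\frac{\PP_{A_j^-}(x=0\mid y=0)\,\PP_{A_j^+}(y=0\mid x=0)}{\PP_{A_j^-}(x=0)\,\PP_{A_j^+}(y=0)}.
\]
Here we used the Markov property in the numerator and cutting in the denominator. The right side is $\alpha(A_j^-)\alpha(A_j^+)$, which is bounded by Lemma~\ref{L:apriori}. This proves~\eqref{E:domination}.

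It remains to show that $\E_{\hat A}s_A\ge1/\alpha(A)$, since $1-1/\alpha\le\alpha-1$. For subgroups $X,Y,Z$, regarded as events, put
\[
\mathbf a(X,Y\mid Z)=\log\frac{\PP(X\cap Y\mid Z)}{\PP(X\mid Z)\PP(Y\mid Z)}\ge0 .
\]
Two uses of the chain rule $\mathbf a(X\cap X',Y)=\mathbf a(X',Y)+\mathbf a(X,Y\mid X')$ give
\[
\mathbf a(X\cap X',Y\cap Y')\ge\mathbf a(X,Y\mid X'\cap Y').
\]
Apply this to the measure in which the core has law $\PP_A$ and all other edges of $\hat A$ are independent. Take $X=\{x=0\}$ and $Y=\{y=0\}$. Let $X'$ and $Y'$ be the events that $k$ is a gradient on $A^-$ and on $A^+$. On $X$, the event $X'$ concerns only edges outside the core, and likewise for $Y$ and $Y'$. So the left side is $\log\alpha(A)$. Conditioning on $X'\cap Y'$ produces $\PP_{\hat A}$, and by~\eqref{E:regen} with $U=V=1$ the right side is $-\log\E_{\hat A}s_A$.
\end{proof}

We use the product bound through independent copies of the configuration. Let $q\ge2$ and $\zeta=e^{2\pi i/q}$. For an observable $F$, let $F^{(1)},\dots,F^{(q)}$ be its values in $q$ independent copies, and put $\tilde F=\sum_{a=1}^q\zeta^aF^{(a)}$.

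\begin{lemma}\label{L:replica}
Let $F_1,\dots,F_n$ be even observables with finite moments, and let $\hat A_1,\dots,\hat A_m$ be disjoint collared annuli. Suppose that for each $j$, every $F_i$ depends only on the inside or only on the outside of $\hat A_j$. Suppose also that the number of $F_i$ inside $\hat A_j$ is not divisible by $q$. Then for $p>1$,
\[
\Big|\E\prod_i\tilde F_i\Big|\le\Big\|\prod_i\tilde F_i\Big\|_{L^p}\prod_j\Big(qC_0\big(\alpha(A_j)-1\big)\Big)^{1-1/p}.
\]
\end{lemma}

\begin{proof}
Let $\chi_j=\prod_as_{A_j}^{(a)}$. We claim that $\E[\prod_i\tilde F_i\prod_{j\in J}\chi_j]=0$ for each nonempty $J$. Pick $j\in J$ and write the integrand as $U\chi_jV$, where $U$ collects the factors inside $\hat A_j$. The function $U$ is even in each copy separately. By~\eqref{E:regen} in each copy, the expectation is a multiple of the integral of $U$ against a product of $q$ identical measures. A cyclic permutation of the copies preserves this measure and multiplies $U$ by a power of $\zeta$ different from $1$. So the integral vanishes.

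It follows that $\E\prod_i\tilde F_i=\E[\prod_i\tilde F_i\prod_j(1-\chi_j)]$. Since $1-\chi_j\le\sum_a(1-s^{(a)}_{A_j})$, Lemma~\ref{L:product} in each copy gives $\E\prod_j(1-\chi_j)\le\prod_jqC_0(\alpha(A_j)-1)$. H\"older's inequality finishes the proof.
\end{proof}

The next three sections improve Lemma~\ref{L:apriori} to $\alpha-1\le(R/r)^{-2+\eps}$ at most scales.

\section{Stable stiffness implies a free field limit}\label{S:GFF}

\begin{definition}
A scale $L=2^j$ is \emph{$T$-stable} for $\beta$ if $j\ge2T$ and $|\rho(\beta,2^iL)-\rho(\beta,L)|\le1/T$ for all $|i|\le T$. A \emph{stable sequence} with stiffness $\rho>0$ is a sequence $(\beta_n,L_n)$ such that $\beta_n\in\cJ$, the scale $L_n$ is $T_n$-stable for $\beta_n$ with $T_n\to\infty$, and $\rho(\beta_n,L_n)\to\rho$.
\end{definition}

By the bound on the total variation, for each $T$ the number of scales that are not $T$-stable is bounded uniformly in $\beta\in\cJ$.

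Fix a stable sequence. A \emph{domain} $D$ is a closed axis-parallel square or square annulus with dyadic rational corners. Let $D_n$ be the graph induced by $L_nD\cap\ZZ^2$. Sample $h$ from $\PP_{D_n}$ at $\beta_n$, and let $\phi_n\in H^1(D)$ be the bilinear interpolation of $z\mapsto h(L_nz)$. For a vector field $t\in L^2$, define a $1$-form $t_n$ by
\[
X_n(t)=\int t\cdot\nabla\phi_n=\ip{t_n}k .
\]
Explicitly, $t_n(e)$ is $L_n$ times the integral of the component of $t$ along $e$ against the tent function on the two rescaled plaquettes adjacent to $e$. We have $|t_n|\le\|t\|_2$. The part of $t_n$ on edges touching a fixed polygonal curve has norm $o(1)$, so by~\eqref{E:bare} it can always be discarded.

\begin{lemma}\label{L:upper}
Let $O$ be a bounded open set and $t\in L^2(O)$. Let $G_n$ be a finite graph containing all edges inside $L_nO$, and let $t'_n$ be a $1$-form on $G_n$ with $|t_n'-t_n|\to0$. Then
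\[
\limsup_n\tfrac12\E_{G_n}\ip{t'_n}k^2\le\limsup_n\log\E_{G_n}e^{\ip{t'_n}k}\le\tfrac\rho2\|t\|_2^2 .
\]
\end{lemma}

\begin{proof}
The first inequality is Lemma~\ref{L:Gin}(v). For the second, H\"older's inequality and~\eqref{E:bare} let us neglect $1$-forms of small norm. We may thus assume that $t$ is constant on each of finitely many dyadic squares inside $O$, and zero elsewhere. Let $\ell_n=2^{-T_n}L_n$, so that $\ell_n\to\infty$ and $\rho(\beta_n,\ell_n)\to\rho$. Cut these squares into copies of $B_{\ell_n}$, and discard the coefficients between the copies.

By the symmetries of the square, a copy on which $t=t_0$ contributes a variable of variance $|t_0|^2\rho(\beta_n,\ell_n)(\ell_n/L_n)^2+o((\ell_n/L_n)^2)$. By~\eqref{E:bare}, its log-Laplace transform is half of its variance plus $O((\ell_n/L_n)^3)$. Summing over the copies gives the claim.
\end{proof}

The following proposition extends the fixed-temperature result of~\cite{OA1,OA2}. As there, the proof proceeds by cutting and folding.

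\begin{proposition}\label{P:GFF}
Let $D$ be a domain.
\begin{enumerate}[(i)]
\item For $u\in H^1(D)$, we have $\E e^{X_n(\nabla u)}\to\exp(\frac\rho2\|\nabla u\|_2^2)$.
\item If $\ell$ is a bounded linear functional on $H^1(D)$ with $\ell(1)\in\ZZ\setminus\{0\}$, then $\E\cos2\pi\ell(\phi_n)\to0$.
\end{enumerate}
Thus $\phi_n$, modulo integers, converges in finite-dimensional distributions to a field $\phi$. This field is the Neumann free field with covariance $\rho(-\Delta)^{-1}$, plus an independent uniform constant in $[0,1)$.
\end{proposition}

\begin{proof}
Pass to a subsequence along which $V_D(t)=\lim\E_{D_n}X_n(t)^2$ exists for all domains $D$ and all $t\in L^2(D)$. By Lemma~\ref{L:upper}, the quadratic form $\rho\|t\|_2^2-V_D(t)$ is nonnegative. Hence
\[
\mathcal N(D)=\{u\in H^1(D):V_D(\nabla u)=\rho\|\nabla u\|_2^2\}
\]
is a closed linear space. By Lemmas~\ref{L:Gin}(v) and~\ref{L:upper}, part (i) follows once we show that $\mathcal N(D)=H^1(D)$. We use three facts.

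First, if $D$ is a square, then $\mathcal N(D)$ contains the coordinate functions. This is~\eqref{E:subadd} with $B_\ell$ a translate of $D_n$ and $L=2^{T_n}L_n$.

Second, if $D'\subset D$ and $u\in\mathcal N(D)$, then $u|_{D'}\in\mathcal N(D')$. Indeed, cutting and Lemma~\ref{L:upper} give $V_D(t)\le V_{D'}(t|_{D'})+\rho\|t\id_{D\setminus D'}\|_2^2$.

Third, let $D$ be a square centred at $0$, let $\vartheta$ be the reflection in an axis or a diagonal, and let $D_+$ be one of the two halves. If $u\in\mathcal N(D)$ and $u\circ\vartheta=-u$, then $u\id_{D_+}\in\mathcal N(D)$. To see this, let $Y(h)=X_n(\nabla u\,\id_{D_+})$, so that $X_n(\nabla u)=Y(h)-Y(h\circ\vartheta)$. Given the heights on the reflection line, the two halves are independent and have mirror-image laws. So $\E[Y(h)Y(h\circ\vartheta)]\ge-o(1)$, and therefore $2V_D(\nabla u\,\id_{D_+})\ge V_D(\nabla u)=2\rho\|\nabla u\,\id_{D_+}\|_2^2$.

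For centred squares, the first and third facts show that $z_1^+$ and $z_2^+$ belong to $\mathcal N(D)$. Their difference is odd under a diagonal reflection, so $\mathcal N(D)$ also contains
\[
g(z)=z_1^+-(z_1^+-z_2^+)\id_{z_1>z_2}=\min(z_1^+,z_2^+).
\]
By restriction, dyadic translation and closedness, all translates of $g$ belong to $\mathcal N(D)$, for every domain $D$. Since $\partial_1\partial_2(\partial_1+\partial_2)g=\delta_0$, every $u\in C_c^\infty(\RR^2)$ is an integral of translates of $g$. Such functions are dense in $H^1(D)$, which proves (i).

For (ii), note that modulo integers $\ell(\phi_n)$ is a linear function of $k$. Let $a\in\ZZ^2$ be large, let $\ell_a$ be the translate of $\ell$ to $D+a$, and let $D^*$ be a square containing $D$ and $D+a$. By cutting,
\[
\big(\E_{D_n}\cos2\pi\ell(\phi_n)\big)^2\le\E_{D^*_n}\cos2\pi(\ell-\ell_a)(\phi_n).
\]
By (i), the right side tends to $\exp(-2\pi^2\rho\|\ell-\ell_a\|^2)$, where the norm is dual to the Dirichlet norm on $D^*$. There is a function equal to $1$ on $D$ and to $0$ on $D+a$ with energy $O(1/\log|a|)$. So this norm diverges as $|a|\to\infty$.
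\end{proof}

\section{Vortices and the gap in the stiffness}\label{S:gap}

A vortex in a box of side $K$ has weight $K^{-\pi\rho}$ and $K^2$ possible positions. This is the energy--entropy argument of~\cite{KT}, and we now prove a finite-scale form of it. For a square $D$, let $H_D$ denote the average over $\partial D$. For $L\ge2$ a power of two, define the \emph{fugacity}
\[
y(\beta,L)=\E_{[0,L]^2}\cos\big(2\pi H_{[0,L]^2}(h)\big)\le1 .
\]

\begin{lemma}\label{L:fugacity}
There is $c>0$ with the following properties.
\begin{enumerate}[(i)]
\item $y(\beta,2)\ge c$ and $y(\beta,2L)\ge c\,y(\beta,L)$.
\item For every stable sequence and every power of two $K\ge16$,
\[
\liminf_n\frac{y(\beta_n,KL_n)}{y(\beta_n,L_n)}\ge cK^{2-\pi\rho}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We start with (ii). Let $D=[0,K]^2$. Choose $m\ge cK^2$ disjoint closed unit squares $D^1,\dots,D^m\subset[K/4,3K/4]^2$ with integer corners. For each $i$ there is a vector field $v^i$ on $D\setminus D^i$ such that
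\[
H_D(\phi)-H_{D^i}(\phi)=\int v^i\cdot\nabla\phi\quad\text{for all }\phi\in H^1(D),\qquad\|v^i\|_2^2\le\frac{\log K}{2\pi}+C .
\]
Indeed, use the radial flow between the circles of radii $1$ and $K/8$ around the centre of $D^i$, and the trace and Poincar\'e inequalities in the two remaining regions.

In the $1$-form $v^i_n$, reroute the coefficient of each boundary edge of $D^i_n$ along the other three sides of the adjacent outer plaquette. This is a change of norm $o(1)$, and it does not affect the pairing with gradients. Let $t^i$ be $2\pi$ times the result, plus a $1$-form on $D^i_n$ that represents $2\pi H_{D^i}$ modulo $2\pi$. Then $\ip{t^i}{\nabla h}=2\pi H_D(\phi_n)$ modulo $2\pi$, for every $i$.

Cut $D_n$ into the graphs $D^i_n$ and the remainder. Let $\Psi(t)$ be the expectation of $\cos\ip tk$ under the resulting product measure. The factor of $\Psi(t^i)$ that comes from $D_n^i$ is exactly $y(\beta_n,L_n)$. Lemmas~\ref{L:Gin}(v) and~\ref{L:upper} bound the other factors, so for large $n$,
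\begin{equation}\label{E:onevortex}
\Psi(t^i)\ge y(\beta_n,L_n)\,e^{-2\pi^2\rho\|v^i\|_2^2-o(1)}\ge cK^{-\pi\rho}\,y(\beta_n,L_n).
\end{equation}

We now add up these contributions. Let $\mathcal T$ be the compact group of $1$-forms modulo $2\pi$ that annihilate all integer gradients on $D_n$. Equip it with Haar measure and put $Z=\int_{\mathcal T}\Psi$. Then
\begin{equation}\label{E:coset}
\E_{D_n}\cos\ip tk=\frac1Z\int_{\mathcal T}\Psi(t+\tau)\,d\tau .
\end{equation}
All the $t^i$ lie in one coset of $\mathcal T$. Let $\nu_i$ be the probability measure on this coset with density $\Psi(\cdot-t^i)/Z$.

We claim that the $\nu_i$ are asymptotically mutually singular. For $i\ne j$, write $t^i-t^j=\tau_1+\tau_2$, where $\tau_1$ is the restriction to $D^i_n$. The product structure gives $\Psi(\tau)\Psi(\tau+\tau_1+\tau_2)=\Psi(\tau+\tau_1)\Psi(\tau+\tau_2)$. By Cauchy--Schwarz and~\eqref{E:coset},
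\[
\int\sqrt{d\nu_i\,d\nu_j}\le\big(\E_{D_n}\cos\ip{\tau_1}k\big)^{1/2}.
\]
Up to a vanishing error, $\ip{\tau_1}k$ equals $2\pi(H_{D^i}(\phi_n)-X_n(v^j\id_{D^i}))$ modulo $2\pi$. So the right side tends to $0$ by Proposition~\ref{P:GFF}(ii), and the claim follows.

Hence there are disjoint sets $E_i$ with $\nu_i(E_i)\to1$. The map $t\mapsto2t^i-t$ preserves $\nu_i$, so we may shrink $E_i$ to make it invariant under this map. Lemma~\ref{L:Gin}(iii) gives
\[
\int_{E_i}\Psi=\int_{E_i-t^i}\frac{\Psi(t^i+\tau)+\Psi(t^i-\tau)}2\,d\tau\ge\Psi(t^i)\,Z\,\nu_i(E_i).
\]
By~\eqref{E:coset}, $y(\beta_n,KL_n)\ge(1-o(1))\sum_i\Psi(t^i)$. With~\eqref{E:onevortex} this proves (ii).

For (i), use a single square of side $L$ at the centre of the square of side $2L$. The rerouted flow has bounded norm. Cutting, Lemma~\ref{L:Gin}(v) and~\eqref{E:bare} then give $y(\beta,2L)\ge c\,y(\beta,L)$. The last two also give $y(\beta,2)\ge c$.
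\end{proof}

\begin{proposition}\label{P:gap}
For all $\eps,\rho_0>0$ there is $C<\infty$ such that for all $\beta\in\cJ$ and $m\ge1$,
\[
\#\big\{1\le j\le m:\ \rho_0\le\rho(\beta,2^j)\le(2-\eps)/\pi\big\}\le\eps m+C .
\]
\end{proposition}

\begin{proof}
Write $r_j=\pi\rho(\beta,2^j)$. If $\beta\ge\beta_c$, then $\rho(\beta)\ge2/\pi$ by monotonicity and Theorem~\ref{T:critical}. Letting $L\to\infty$ in~\eqref{E:subadd} gives $r_j>2-\eps$ for all $j\ge C$.

Let $\beta<\beta_c$ and $\eta=\eps^2/2$. By monotonicity and Theorem~\ref{T:critical}, $r_j\le2+\eta$ for $j\ge C$. We may assume that the index $m$ is itself counted. Then~\eqref{E:subadd} gives $\rho(\beta,2^j)\ge\rho_0/2$ for $C\le j\le m$.

Fix a power of two $K\ge16$ with $K^{-\eta}<c$, where $c$ is the constant of Lemma~\ref{L:fugacity}. There is $T$ such that
\[
y(\beta,K2^j)\ge K^{2-r_j-\eta}\,y(\beta,2^j)
\]
whenever $2^j$ is $T$-stable and $\rho(\beta,2^j)\ge\rho_0/2$. Otherwise we could extract a stable sequence violating Lemma~\ref{L:fugacity}(ii). For the boundedly many other $j\le m$, use Lemma~\ref{L:fugacity}(i).

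The product of the ratios $y(\beta,K2^j)/y(\beta,2^j)$ over $j\le m$ telescopes, and it is bounded because $y\le1$. So $\sum_{j\le m}(2-r_j-\eta)\le C$, that is,
\[
\sum_{j\le m}(2+\eta-r_j)\le\eps^2m+C .
\]
All but boundedly many terms are nonnegative, and each counted index contributes at least $\eps$.
\end{proof}

\begin{remark}\label{R:input}
This is the only use of Theorem~\ref{T:critical}. The telescoping argument alone shows that $\rho(\beta)\notin(0,2/\pi)$ for every $\beta$. By monotonicity and~\eqref{E:subadd}, this already gives Proposition~\ref{P:gap} on compact intervals that avoid the single point $\inf\{\beta:\rho(\beta)>0\}$.
\end{remark}

\section{A free field limit implies fast regeneration}\label{S:fast}

\begin{proposition}\label{P:alpha}
There is $C<\infty$ such that for every stable sequence with $\pi\rho\ge1$ and every power of two $K\ge C$,
\[
\limsup_n\alpha\big(A(L_n,KL_n)\big)\le1+C\big(K^{-2}+K^{-\pi\rho}\big).
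\]
\end{proposition}

A flat circuit has exponentially small probability, so Proposition~\ref{P:GFF} does not apply directly. We shield each circuit by a ring in which the field is given a mass. We then show that the two circuits interact only through the two rings, and compute the interaction of the rings in the limit.

Let $D=\{1\le|z|_\infty\le K\}$, and write $\E$ for $\E_{D_n}$. Let $\cR$ and $\cR'$ be the rings $[-s-1,s+1)^2\setminus[-s,s)^2$ with $s=2$ and $s=K-2$. For a large power of two $M$, define
\[
S=\sum_{m\in\ZZ}\exp\Big(-\frac{M^2}{L_n^2}\sum_{x\in L_n\cR}(h_x-m)^2\Big),
\]
and define $S'$ in the same way from $\cR'$. By Poisson summation, both are positive definite functions of $k$. We let $n\to\infty$ first and $M\to\infty$ afterwards. In the next two subsections constants may depend on $K$, and all statements apply to both rings.

\subsection{Convergence of the massive rings}
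A \emph{block} is a half-open dyadic square $b\subset\cR$, and $h_b$ is the average of $h$ over $L_nb$.

\begin{lemma}\label{L:wick}
Fix $M$. After multiplication by constants depending on $n$, the variables $S$ and $S'$ are bounded in every $L^p$. Jointly with $\phi_n$, they converge in law to
\[
\mathbf S=\sum_{m\in\ZZ}\exp\Big(-M^2\int_{\cR}:\!(\phi-m)^2\!:\Big)
\]
and its analogue $\mathbf S'$, where the colons denote the Wick square.
\end{lemma}

\begin{proof}
For a block $b$ of side $2^{-j}$, $1\le j\le\log_2L_n$, let $\eta_b=h_b-h_{b^*}$, where $b^*$ is the parent block. Let $Q_j=4^{-j}\sum_b\eta_b^2$, the sum being over blocks of this side. Orthogonality of the Haar decomposition gives
\[
L_n^{-2}\sum_{x\in L_n\cR}(h_x-m)^2=\sum_{b\text{ of side }1}(h_b-m)^2+\sum_{j\ge1}Q_j .
\]
By the discrete Poincar\'e inequality and~\eqref{E:bare}, the $\eta_b$ have bounded moments. We claim that there is $c>0$ such that for every integer $p$,
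\begin{equation}\label{E:conc}
\|Q_j-\E Q_j\|_{L^{2p}}\le C_p2^{-cj}.
\end{equation}
Take $q=2$ in Lemma~\ref{L:replica}. By Jensen's inequality it is enough to bound $\E\tilde Q_j^{2p}$. Up to a constant, this is the average of $\E\prod_i\tilde F_i$, with $F_i=\eta_{b_i}^2$, over all $2p$-tuples of blocks.

Call an entry of a tuple isolated if no other entry is within distance $2^{-j/2}$. The proportion of tuples with fewer than $p$ isolated entries is at most $C_p2^{-jp/2}$. By Lemma~\ref{L:apriori}, collared annuli of a large fixed aspect ratio have $2C_0(\alpha-1)\le1/4$. Around each isolated block we can place $cj-C$ disjoint such annuli, with radii between $2^{2-j}L_n$ and $2^{-2-j/2}L_n$. Lemma~\ref{L:replica} with exponent $2$ gives a factor $1/2$ for each of them. This proves~\eqref{E:conc}.

Let $j^*$ be the largest $j$ with $|Q_j-\E Q_j|>2^{-cj/2}$, or $0$ if there is none. Since $c$ does not depend on $p$, all exponential moments of $j^*$ are bounded. Since $Q_j\ge0$ and $\E Q_j\le C$, we have $\sum_j(\E Q_j-Q_j)\le Cj^*+C$. So $S\exp(M^2\sum_j\E Q_j)$ is bounded in every $L^p$.

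For a fixed block $b$, the variable $h_b$ differs from the mean of $\phi_n$ over $b$ by $o(1)$ in $L^2$. So each finite part of $\sum_j(Q_j-\E Q_j)$ converges by Proposition~\ref{P:GFF}, and~\eqref{E:conc} controls the tail. The limiting series is the Haar expansion of the Wick square, up to an additive constant.
\end{proof}

Let $\mu$ be the probability measure on $h\in\ZZ^{V(D_n)}$ with weight
\[
\prod_eI_{\nabla h_e}(\beta_n)\prod_{x\in L_n\cR}e^{-M^2h_x^2/L_n^2}.
\]
Lemma~\ref{L:Gin} applies to $\mu$, with the heights in the ring as additional coordinates. For functions $F$ of $k$ we have $\mu(F)=\E[FS]/\E S$. By Lemma~\ref{L:wick}, joint moments of block averages under $\mu$ converge to those of the centred Gaussian field with precision form
\begin{equation}\label{E:massive}
\rho^{-1}\int_D|\nabla\phi|^2+2M^2\int_{\cR}\phi^2 .
\end{equation}

\subsection{Screening}
We use the sign clusters of the height function, as in~\cite{LO,Lam}.

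\begin{lemma}\label{L:screen}
There are numbers $p_{n,M}$ with $\lim_M\limsup_np_{n,M}=0$ such that
\[
(1-p_{n,M})\,\E[XSY]\,\E[S]\le\E[XS]\,\E[SY].
\]
This holds for every positive definite $X\ge0$ that depends on $k$ in $\{|x|_\infty\le sL_n\}$, and every bounded $Y\ge0$ that depends on $k$ in $O=\{|x|_\infty\ge(s+1)L_n\}$.
\end{lemma}

\begin{proof}
Given $h\sim\mu$, close each edge $xy$ independently with probability $I_{|h_x|+|h_y|}(\beta_n)/I_{h_x-h_y}(\beta_n)$, and open it otherwise. Open edges join nonzero heights of the same sign. Given $|h|$ and the open edges, the signs of the clusters are independent and uniform.

Let $\cC$ be the union of the clusters that meet a fixed set of vertices, and let $\mu^{\cC}=\mu(\cdot\mid h=0\text{ on }\cC)$. Condition on $\cC$ and on the heights and edges in it. An edge from $x\in\cC$ to $y\notin\cC$ then has weight $I_{|h_x|+|h_y|}(\beta_n)$. The first-passage decomposition of continuous-time random walk gives
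\[
I_{a+b}(\beta)=\int_0^\beta\frac atI_a(t)\,I_b(\beta-t)\,dt\qquad(a\ge1,\ b\ge0).
\]
So the conditional law of $h^\circ=h\id_{\cC^c}$ is a mixture of measures obtained from $\mu^{\cC}$ by lowering $\beta_n$ on some edges. In particular it is symmetric, and
\begin{equation}\label{E:explore}
\mu\big(X(h^\circ)\mid\cC,h|_{\cC}\big)\ge\mu^{\cC}(X),\qquad\mu\big((h^\circ_b)^2\mid\cC,h|_{\cC}\big)\le\mu^{\cC}(h_b^2).
\end{equation}

\emph{Step 1: a large cluster reduces the variance.} Let $\delta$ be a small power of two. Let $\Gamma_1$ and $\Gamma_2$ be the sets of blocks of side $\delta/M$ that meet the curves $|z|_\infty=s+\frac14$ and $|z|_\infty=s+\frac34$. For the Gaussian field~\eqref{E:massive}, the average over such a block has variance between $c\log(1/\delta)$ and $C_\delta$. The lower bound comes from a logarithmic test function supported within distance $1/M$, and the upper bound from the Poincar\'e inequality at scale $1/M$. The standard Agmon estimate across the ring bounds the covariance between blocks of $\Gamma_1$ and $\Gamma_2$ by $C_\delta e^{-cM}$.

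Call a cluster \emph{large} if its diameter is at least $L_n/8$. Suppose that $\cC$ contains a large cluster meeting $b\in\Gamma_1\cup\Gamma_2$. Within the threefold enlargement of $b$, it meets at least $\delta L_n/M$ consecutive rows or columns. Sum along these lines and use the Poincar\'e inequality. This shows that $h_b=\ip tk$ with $|t|\le C$ whenever $h$ vanishes on $\cC$. So $\mu^{\cC}(h_b^2)\le C$ by~\eqref{E:bare}, with $C$ independent of $\delta$.

Fix $\delta$ so small that $\mu(h_b^2)\ge C+1$ for large $n$. For any $\cC$ we have $\mu^{\cC}(h_b^2)\le\mu(h_b^2)$. Thus~\eqref{E:explore} gives
\begin{equation}\label{E:loss}
\mu\big(h_b^2\mid\cC,h|_{\cC}\big)\le(h\id_{\cC})_b^2+\mu(h_b^2)-\id\{\text{a large cluster in }\cC\text{ meets }b\}.
\end{equation}

\emph{Step 2: crossing clusters carry little mass.} For a cluster $\gamma$ let $m_b(\gamma)=(|h|\id_\gamma)_b$. Take $a\in\Gamma_1$, $b\in\Gamma_2$ and $x\in L_na$. Apply~\eqref{E:loss} to the cluster of $x$, multiply by $|h_x|$, and take expectations. Both $|h_x|$ and $h_b^2$ are limits of positive mixtures of functions $1-\cos\ip th$. So $\mu(|h_x|h_b^2)\ge\mu(|h_x|)\mu(h_b^2)$ by Lemma~\ref{L:Gin}(i). Averaging over $x$ gives
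\[
\mu\Big(\sum_{\gamma\text{ meets }b}m_a(\gamma)\Big)\le\mu\Big(\sum_\gamma m_a(\gamma)m_b(\gamma)^2\Big)\le\mu\big(h_ah_b+h_ah_b^3\big)\le Ce^{-cM}+o(1).
\]
The middle step uses $m_b^2\le m_b+m_b^3$ and the independence of the signs. The last step uses Wick's formula for the limiting field.

\emph{Step 3: there is no crossing cluster.} Now let $\cC$ be the union of the clusters meeting $O$. By~\eqref{E:loss} for $a\in\Gamma_1$, the independence of the signs, and Cauchy--Schwarz,
\[
\mu(\cC\text{ meets }a)\le\mu\Big(\sum_{\gamma\subset\cC}m_a(\gamma)^2\Big)\le\mu\Big(\sum_{\gamma\subset\cC}m_a(\gamma)\Big)^{1/2}\mu\big(h_a^2+h_a^4\big)^{1/2}.
\]
A cluster in $\cC$ that meets $a$ also meets a block of $\Gamma_2$. Let $p_{n,M}$ be the probability that $\cC$ meets a block of $\Gamma_1$. Step~2 gives $\limsup_np_{n,M}\le CM^{3/2}e^{-cM}$.

On the complementary event, $X(h)=X(h^\circ)$. Since $X\ge0$ and $\cC\supset O$, we get $\mu(X)\ge(1-p_{n,M})\mu^O(X)$ from~\eqref{E:explore} and Lemma~\ref{L:Gin}(ii). Finally, Lemma~\ref{L:Gin}(i) gives $\mu(X\mid h|_O)\le\mu^O(X)$, and so $\mu(XY)\le\mu^O(X)\mu(Y)$.
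\end{proof}

\subsection{The interaction of the rings}

\begin{proof}[Proof of Proposition~\ref{P:alpha}]
Let $F$ and $F'$ be the indicators that the inner and the outer circuit are flat. Apply Lemma~\ref{L:Gin}(i) to $S$ and $F'$ given $F$, and then to $FS$ and $S'$ given $F'$. This gives
\[
\alpha(D_n)=\frac{\E[FF']}{\E F\,\E F'}\le\frac{\E[FSS'F']}{\E[FS]\,\E[S'F']}.
\]
Next apply Lemma~\ref{L:screen} to the inner ring with $(X,Y)=(F,S'F')$, and to the outer ring with $(X,Y)=(S,F')$. Together with Lemma~\ref{L:wick}, this gives
\[
\limsup_n\alpha(D_n)\le\limsup_M\frac{\E[\mathbf S\mathbf S']}{\E\mathbf S\,\E\mathbf S'} .
\]
It remains to bound this Gaussian ratio with constants independent of $M$ and $K$.

Let $\bar\phi$ be the mean of $\phi$ over $\cR$, and let $\mathbf S_0=\exp(-M^2\int_{\cR}:\!(\phi-\bar\phi)^2\!:)$. Use primes for the outer ring. By Poisson summation, $\mathbf S$ is proportional to $\mathbf S_0\sum_jc_je^{2\pi ij\bar\phi}$, with $0<c_j\le c_0=1$. Integrating out the uniform constant gives
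\begin{equation}\label{E:ratio}
\frac{\E[\mathbf S\mathbf S']}{\E\mathbf S\,\E\mathbf S'}\le\frac{\E[\mathbf S_0\mathbf S_0']}{\E\mathbf S_0\,\E\mathbf S'_0}\sum_{j\in\ZZ}e^{-2\pi^2j^2v}.
\end{equation}
Here $v$ is the variance of $\bar\phi-\bar\phi'$ under the Gaussian law tilted by $\mathbf S_0\mathbf S_0'$. The tilt adds no energy to functions that are constant on each ring. Testing with the logarithmic function between the circles of radii $5$ and $K/2$ gives $v\ge\frac\rho{2\pi}\log(K/10)$. So the sum in~\eqref{E:ratio} is at most $1+CK^{-\pi\rho}$.

For the other factor, work in $H^1(D)/\RR$ with the Dirichlet inner product. Let $P$ be the orthogonal projection onto the orthogonal complement of the functions constant on $\cR$, and define $P'$ from $\cR'$. Then $\mathbf S_0$ and $\mathbf S_0'$ are exponentials of nonpositive quadratic forms in two standard Gaussian vectors, with cross-covariance $\Sigma=PP'$. Gaussian integration, first with finitely many Haar modes, gives
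\[
\frac{\E[\mathbf S_0\mathbf S_0']}{\E\mathbf S_0\,\E\mathbf S'_0}=\det(1-B\Sigma B'\Sigma^*)^{-1/2}
\]
for some operators $0\le B,B'\le1$. This is at most $\exp\|\Sigma\|_{\mathrm{HS}}^2$ if $\|\Sigma\|_{\mathrm{HS}}^2\le1/2$. It therefore suffices to show that $\|\Sigma\|^2_{\mathrm{HS}}\le CK^{-2}$.

Let $u$ be a unit vector in the range of $P'$. It is harmonic in $D\cap\{|z|<K/2\}$, with the Neumann condition on the inner boundary. Let $u_0$ be the harmonic function in the full disc $\{|z|<K/2\}$ that agrees with $u$ on the circle. By scaling, $\|\nabla u_0\|_2\le C$, and so $|\nabla u_0|\le C/K$ on $\{|z|\le5\}$. Extend $u-u_0$ into the hole $[-1,1]^2$ with comparable energy, and test the equations for $u$ and $u_0$ against it. This gives $\|\nabla(u-u_0)\|_2\le C\|\nabla u_0\|_{L^2([-1,1]^2)}\le C/K$. By interior regularity, $|\nabla u|\le C/K$ on $\cR$.

Hence $\sum_i|\nabla u_i(z)|^2\le CK^{-2}$ for $z\in\cR$ and any orthonormal basis $(u_i)$ of the range of $P'$. The function $Pu$ has the least energy among those that agree with $u$ on $\cR$ up to a constant. So $\|\nabla Pu\|_2\le C\|\nabla u\|_{L^2(\cR)}$ by Sobolev extension. We conclude that $\|\Sigma\|_{\mathrm{HS}}^2=\sum_i\|\nabla Pu_i\|_2^2\le CK^{-2}$.
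\end{proof}

\section{Fast regeneration implies smoothness}\label{S:end}

We first combine the estimates on $\alpha$ into a statement that is uniform in $\beta$.

\begin{proposition}\label{P:most}
Let $\eps\in(0,1)$. For every sufficiently large power of two $K$ there is $C<\infty$ such that, for all $\beta\in\cJ$ and $m\ge1$, the bound
\begin{equation}\label{E:good}
\alpha\big(A(2K^j,K^{j+1}/4)\big)\le1+K^{-2+\eps}
\end{equation}
holds for all but at most $\eps m+C$ indices $j\in\{1,\dots,m\}$.
\end{proposition}

\begin{proof}
Put $L=2K^j$. Take $K$ so large that the bound of Proposition~\ref{P:alpha}, for aspect ratio $K/8$ and $2-\eps/2\le\pi\rho\le\pi\max\cJ$, is strictly below $1+K^{-2+\eps}$. Then there is $T$ such that~\eqref{E:good} holds whenever $L$ is $T$-stable and $\pi\rho(\beta,L)\ge2-\eps/2$. Otherwise we could extract a stable sequence contradicting that proposition.

Increase $T$ and apply Lemma~\ref{L:apriori} with $\ell=2^{-T}L$. This gives $\rho_0>0$ such that~\eqref{E:good} also holds whenever $L$ is $T$-stable and $\rho(\beta,L)\le\rho_0$. Boundedly many scales are not $T$-stable. The remaining scales are counted by Proposition~\ref{P:gap}, used with $\eps/(2\log_2K)$ in place of $\eps$.
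\end{proof}

Write $\kappa$ for the joint cumulant under the current measure on the torus.

\begin{proposition}\label{P:tree}
Fix $n\ge2$, $\eps>0$, and $n$ even polynomials in finitely many values of the current. Let $F_1,\dots,F_n$ be their translates to points $x_1,\dots,x_n\in\TT_N$. Then
\[
|\kappa(F_1,\dots,F_n)|\le C\,d^{-2+\eps}\prod_{i=1}^{n-1}d_i^{-2},
\]
where $C$ does not depend on $N$, on the points, or on $\beta\in\cJ$.
\end{proposition}

\begin{proof}
Take $q=n$ copies. The joint cumulant of $(\tilde F_i)_{i\in B}$ is $\sum_a\zeta^{a|B|}$ times that of $(F_i)_{i\in B}$, so it vanishes unless $|B|=n$. This gives Cartier's formula (see~\cite{Syl})
\[
\kappa(F_1,\dots,F_n)=\frac1n\,\E\prod_i\tilde F_i .
\]
Let $\eta>0$ be small. Take $K$ as in Proposition~\ref{P:most} for $\eta$, and so large that $nC_0\le K^\eta$. Let $r_0$ be such that each $F_i$ depends on edges within distance $r_0$ of $x_i$. Call $j\ge1$ \emph{clean} if
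\begin{itemize}
\item $r_0<K^{j-1}$ and $K^j\le d$,
\item no distance between two of the points lies in $[K^{j-1},2K^{j+1}]$, and
\item the bound~\eqref{E:good} holds with $\eta$ in place of $\eps$.
\end{itemize}
All but $\eta\log_Kd+C$ of the indices with $K^j\le d$ are clean.

For clean $j$, the points split into groups of diameter less than $K^{j-1}$, at mutual distances greater than $2K^{j+1}$. By the defining property of a minimal spanning tree, the number of groups is $1+\#\{i:d_i\ge K^j\}\ge2$. In particular $N>4K^{j+1}$. Centre a copy of the collared annulus $A(K^j,K^{j+1}/2)$ at one point of each group.

The annuli with the same index are disjoint. If $j<j'$ are clean, each annulus with index $j$ lies in the hole of one with index $j'$. So all the annuli are disjoint, and each has between $1$ and $n-1$ of the observables inside it. Their number is at least
\[
\log_K\Big(d\prod_id_i\Big)-n\eta\log_Kd-C .
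\]
Apply Lemma~\ref{L:replica} with $p=1/\eta$. The $L^p$ norm is bounded by~\eqref{E:moments}, and each annulus contributes a factor at most $K^{-(2-2\eta)(1-\eta)}\le K^{-2+4\eta}$. Hence
\[
|\kappa(F_1,\dots,F_n)|\le C\Big(d\prod_id_i\Big)^{-2}d^{\,6n\eta}.
\]
It remains to take $\eta\le\eps/(6n)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:tree}]
The planar XY model has a unique translation invariant Gibbs measure~\cite{BFL,MMP}. So the spin correlations on $\TT_N$ converge to those on $\ZZ^2$. For distinct edges, differentiating $\log Z$ in the individual coupling constants gives
\[
\beta^n\langle\mathcal E_{e_1};\dots;\mathcal E_{e_n}\rangle_{\TT_N,\beta}=\kappa(|\n|_{e_1},\dots,|\n|_{e_n}).
\]
Theorem~\ref{T:tree} thus follows from Proposition~\ref{P:tree} by letting $N\to\infty$.

Let $F$ be an even polynomial in finitely many values of the current. The weight of a current is proportional to $\beta^{\sum_e|\n|_e}$, so
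\[
\Big(\beta\frac d{d\beta}\Big)^n\E F=\sum_{e_1,\dots,e_n}\kappa(F,|\n|_{e_1},\dots,|\n|_{e_n}).
\]
By Proposition~\ref{P:tree} with $\eps=1$, each term is at most $C\prod_{i=1}^nd_i^{-2-1/n}$. Summing over the possible trees on $n+1$ labelled points bounds the total by
\[
C(n+1)^{n-1}\Big(\sum_{x\in\ZZ^2}\max(1,|x|_\infty)^{-2-1/n}\Big)^n<\infty .
\]
So all derivatives of $\E F$ are bounded on $\cJ$, uniformly in $N$.

If $\sum_v\q_v\ne0$, then $\langle\sigma^{\q}\rangle=0$. Otherwise $\q=\delta\mathbf m$ for a finitely supported current $\mathbf m$. Let $F$ be the average of the polynomial in~\eqref{E:moments} and its reversal. Then all derivatives of $\langle\sigma^{\q}\rangle_{\TT_N,\beta}$ are bounded on $\cJ$, uniformly in $N$. By the Arzel\`a--Ascoli theorem, the limit $\langle\sigma^{\q}\rangle_{\ZZ^2,\beta}$ is infinitely differentiable on $\cJ$.

Finally, the derivative of $N^{-2}\log Z_{\TT_N,\beta}$ is $2\langle\mathcal E_e\rangle_{\TT_N,\beta}$. So $f'(\beta)=2\langle\mathcal E_e\rangle_{\ZZ^2,\beta}$, which is infinitely differentiable. Since $\cJ$ can be taken arbitrarily large, Theorem~\ref{T:main} follows.
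\end{proof}

\end{document}
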